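\documentclass[reqno,oneside]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\me}{\mathbb{E}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{assertion}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\title{Renewal bounds for prime chains: the height of a typical Pratt tree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A prime chain is a sequence of primes $p_0>p_1>\dots>p_k$ in which $p_i$ divides $p_{i-1}-1$. The chains with $p_0=p$ form the Pratt tree of $p$, and $H(p)$ denotes the number of primes in the longest of them. We prove the folklore conjecture that $H(p)=O(\log\log p)$ for almost all primes $p$, with an exponential bound for the upper tail. The best previous bound, due to Ford, Konyagin and Luca, was $(\log p)^{0.9503}$. We deduce that, for almost all $N$, the number of iterations of Carmichael's function needed to reach $1$ from $N$ has order $\log\log N$. The proof is unconditional. It combines bounds for high convolution powers of functions of linear growth with upper bound sieves and an entropy argument.
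\end{abstract}

\keywords{Convolution, entropy, Pratt tree, prime chain, sieve}
\subjclass[2020]{Primary: 11N05, 11N36; secondary: 11N37, 60K05}

\maketitle
\tableofcontents

\section{Introduction}

The Pratt tree of a prime $p$ has $p$ at its root, and the children of a vertex $q$ are the prime factors of $q-1$. It was introduced in \cite{Pratt} as a certificate of primality. Its height is given by
$$
H(2)=1,\qquad H(p)=1+\max_{q\mid p-1}H(q),
$$
so that trivially $H(p)\le 1+\log p/\log 2$. A systematic study of these trees can be found in \cite{FKL}.

Regard the vertex $q$ as born at time $\log\log p-\log\log q$. If shifted primes factored like independent random integers, the birth times would form a general branching process generated by uniform stick-breaking. In that process the mean number of $j$th generation individuals born by time $t$ is $t^j/j!$, and the height at time $t$ is about $et$; see \cite[Section 6]{FKL} and \cite[Section 2]{BIMR}. This supports the folklore conjecture, recorded in \cite{FKL}, that $H(p)=O(\log\log p)$ for almost all primes. The purpose of this article is to prove it.

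We need some notation. The letters $p,q,\ell$ denote primes. From now on a {\it chain} of {\it length} $k\ge0$ is a sequence of odd primes $p_0,\dots,p_k$ such that
$$
p_{i-1}=m_ip_i+1,\quad 1\le i\le k,
$$
with even integers $m_i$. We call $p_0$ its {\it top}, $p_k$ its {\it bottom} and $(m_1,\dots,m_k)$ its {\it word}. `Almost all' refers to natural density, relative to the primes where appropriate.

There are three reasons for being interested in the conjecture.
\begin{enumerate}
\item[1)] The height is the number of rounds in the recursive verification of Pratt's certificate.
\item[2)] Pratt trees govern the iterates of Euler's function $\varphi$ and Carmichael's function $\lambda$, and several conjectures on these iterates depend on the height \cite{EGPS,Harland,MP}.
\item[3)] The conjecture tests the branching model in a number of generations that grows with $p$. Fixed generations are much better understood \cite{BKW,OpenAI}.
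\end{enumerate}

Bohun, Iksanov, Marynych and Rashytov \cite{BIMR} showed that the $j$th convolution power of a function which is linear up to a bounded error can be controlled while $j$ grows. We apply this to the intensity of the multipliers $m_i$ that have no small prime factor, and combine it with the sifted chains of \cite{FKL}. It supplies a factorial which cancels the factorial lost in a sieve of high dimension. An exponential tilt of the same intensity shows that at most $e^{a+o(L)}$ chains of length $L$ with a given bottom satisfy $m_1\cdots m_L\le e^a$, when $a=o(L\log L)$. The latter bound just fails to exclude long chains. Most of our work goes into improving it to $e^{a-cL}$, by an argument modelled on Tao's entropy decrement \cite{Tao}.

Section \ref{results} states our theorems and compares them with earlier work. They are proved in Section \ref{proofs}. Four sieve estimates are deferred to the appendix.

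\section{Results}\label{results}

\subsection{The height of a Pratt tree}

\begin{thm}\label{thm:height}
There is an absolute constant $C_*$ such that, for all sufficiently large $x$ and all $n\ge\log\log x$,
$$
\sum_{p\le x,\ H(p)\ge C_*n}\frac1p\le e^{-n}.
$$
\end{thm}

Take $n=\log\log x+h/C_*$ and recall the lower bound in Proposition \ref{known}(a) below. This gives the following.

\begin{cor}\label{cor:height}
For all sufficiently large $x$ and all $h\ge0$,
$$
\#\{p\le x: H(p)\ge C_*\log\log x+h\}\le \frac{x}{\log x}\,e^{-h/C_*}.
$$
In particular, $H(p)\asymp\log\log p$ for almost all primes $p$.
\end{cor}

\begin{rem}
The sharper conjecture of \cite{FKL}, that $H(p)$ has normal order $e\log\log p$, remains open. Our constant $C_*$ is very large and we do not compute it.
\end{rem}

\subsection{Condensed chains}

The main ingredient of Theorem \ref{thm:height} is a bound for long chains with small multipliers. It holds for every bottom, with no exceptional set.

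\begin{thm}\label{thm:condensed}
There is an absolute constant $c_*>0$ with the following property. If $L\ge 1/c_*$, $q>L$ and $a\le c_*L\log L$, then at most $e^{a-c_*L}$ chains of length $L$ with bottom $q$ satisfy $m_1\cdots m_L\le e^a$.
\end{thm}

\subsection{Iterates of Carmichael's and Euler's functions}

Denote by $\mathcal L(N)$ the number of iterations of $\lambda$ needed to reach $1$ from $N$, and by $\varphi_j$ the $j$th iterate of $\varphi$.

\begin{thm}\label{thm:iterates}
(a) For almost all $N$, $\mathcal L(N)\asymp\log\log N$.

\noindent (b) There is an absolute constant $C^*$ such that, for large $x$ and every prime $q\ge(\log x)^{C^*}$, at most $2x/\log x$ integers $N\le x$ satisfy $q\mid\varphi_j(N)$ for some $j\ge0$.
\end{thm}

Part (a) confirms the conjectured order of $\mathcal L(N)$; see \cite{Harland,MP}. Part (b) is the first half of Conjecture 1 in \cite{EGPS}, except that the conjectured exponent $1+\eps$ is replaced with $C^*$.

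\subsection{Previously known results}

To our knowledge, the following were the best bounds available.

\begin{assertion}\label{known}
(a) For every $c<(e^{-1}+\log 2)^{-1}$ and almost all primes $p$,
$$c\log\log p<H(p)\le(\log p)^{0.9503}.$$
(b) For almost all $N$, $\log\log N\ll\mathcal L(N)\ll(\log N)^{0.9503}$.
\end{assertion}

Part (a) is Theorems 3 and 4 of \cite{FKL}. The lower bound with an unspecified constant is due to K\'atai \cite{Katai}. Part (b) is due to Harland \cite{Harland}. Only the two lower bounds are used here. The recent preprint \cite{OpenAI} obtains the Poisson--Dirichlet law for the first generation of the tree. That law does not control later generations, and we do not use it.

\section{Proofs}\label{proofs}

\subsection{Preparatory results}

The letter $C$ denotes absolute constants which may change from line to line.

A {\it word} $w=(m_1,\dots,m_k)$ is a finite sequence of integers $m_i\ge2$. Put $|w|=k$, $w_{(i,j]}=(m_{i+1},\dots,m_j)$ and
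$$
w(x)=m_1(m_2(\cdots(m_kx+1)\cdots)+1)+1=A(w)x+B(w).
$$
Then $A(w)=m_1\cdots m_k$ and $0\le B(w)<A(w)$. Along a chain, $p_i=w_{(i,j]}(p_j)$. We use two simple facts.
\begin{enumerate}
\item[(F1)] At most $3X^2$ words satisfy $A(w)\le X$, because $\sum_wA(w)^{-2}=(2-\zeta(2))^{-1}<3$.
\item[(F2)] At most $\log p/\log q$ chains have top $p$ and bottom $q$. This follows by induction on $p$.
\end{enumerate}

The first bound in the next lemma is the majorant from the proof of Proposition 3.1 in \cite{BIMR}, in the case of a bounded error. Here $\ast$ denotes Lebesgue--Stieltjes convolution.

\begin{lemma}\label{lem:conv}
Let $V$ be nondecreasing, right-continuous and zero on $(-\infty,0)$, with $V(t)\le1+\alpha t$ for $t\ge0$. Then, for $j\ge0$, $t\ge0$ and $\sigma>0$,
$$
V^{\ast(j)}(t)\le\sum_{i=0}^j\binom ji\frac{(\alpha t)^i}{i!}\le e^{\sigma t}\Big(1+\frac\alpha\sigma\Big)^j,
\qquad \int_{[0,\infty)}e^{-\sigma y}\,{\rm d}V(y)\le1+\frac\alpha\sigma.
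$$
\end{lemma}
\begin{proof}
Replace the $j$ factors one at a time with $1+\alpha t$, whose $j$th convolution power is the binomial sum. Then use $(\sigma t)^i/i!\le e^{\sigma t}$. The last inequality follows on integrating by parts.
\end{proof}

Let $z\ge2$. An integer is {\it $z$-smooth} if all its prime factors are at most $z$, and {\it $z$-rough} if none is. By Mertens' theorem, Lemma \ref{lem:conv} applies with $\alpha=C/\log z$ to
$$
V_z(t):=\sum_{r\le e^t,\ r\ z\text{-rough}}\frac1r .
$$
A word of length $k$ is {\it $z$-admissible} if, for some positive integer $x$, all the numbers $w_{(i,k]}(x)$, $0\le i\le k$, are $z$-rough. If a chain has bottom larger than $z$, then all subwords of its word are $z$-admissible. Write $m_i=s_ir_i$, with $s_i$ $z$-smooth and $r_i$ $z$-rough. The following is a version of the row sum computation in \cite[Section 2]{FKL}.

\begin{lemma}\label{lem:row}
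For each word $u$, let $f_u$ be a nonnegative function on the $z$-rough integers with sum at most $1$. Then
$$
\sum_{|w|=k,\ w\ z\text{-admissible}}\ \prod_{i=1}^k\frac{f_{w_{(0,i-1]}}(r_i)}{s_i}\le e^{2z}.
$$
\end{lemma}
\begin{proof}
Put $P=\prod_{\ell\le z}\ell\le e^{2z}$. An admissible word gives reduced residues $b_0,\dots,b_k$ modulo $P$ with $b_{i-1}\equiv s_ir_ib_i+1$. Fix $b_{i-1}$ and $r_i$, and put $d=\gcd(b_{i-1}-1,P)$. A reduced solution $b_i$ exists only if $s_i$ has the same prime factors as $d$, and then there are $\varphi(d)$ solutions. The sum of $1/s_i$ over such $s_i$ is $1/\varphi(d)$. So the successive summations over $(m_k,b_k),\dots,(m_1,b_1)$ each contribute at most $1$. There are at most $P$ values of $b_0$.
\end{proof}

Taking point masses for the $f_u$, we see that for any prescribed $r_1,\dots,r_k$,
\begin{equation}\label{eq:row1}
\sum\frac1{s_1\cdots s_k}\le e^{2z},
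\end{equation}
the sum being over the $z$-admissible words with these rough parts. Taking $f_u(r)$ proportional to $r^{-1-\sigma}$ and using Lemma \ref{lem:conv}, we get
\begin{equation}\label{eq:row2}
\sum_{|w|=k,\ w\ z\text{-admissible}}A(w)^{-1-\sigma}\le e^{2z}\Big(1+\frac{C}{\sigma\log z}\Big)^k .
\end{equation}

Finally, let $\Ent$ denote Shannon entropy. For random variables with finitely many values and a function $f\ge0$ that is positive on the range of $X$,
\begin{gather}
\Ent(X)+\me\log f(X)\le\log\sum_xf(x),\label{eq:gibbs}\\
\Ent(X)+\Ent(X')-\Ent(X,X')\ge\Ent(Y)-\Ent(Y\mid X)-\Ent(Y\mid X').\label{eq:mutual}
\end{gather}
The first is Jensen's inequality, which we also apply conditionally. The second follows from the chain rule.

\subsection{Results on the values taken by words}

We need two lemmas which say that $w(x)$ cannot be concentrated on a small set as $w$ varies.

\begin{lemma}\label{lem:class}
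Let $k$ be large, let $W$ be the product of the primes in $(k,2k]$, and put $X=e^{k/20}$. Call a word minimal if $A(w)>X$ and this fails once the last letter is deleted. Let $q>2k$, $\sigma\ge1/k$ and $\xi\in\mathbb Z$. Then the sum of $A(w)^{-1-\sigma}$ over the minimal words of chains with bottom $q$ and top congruent to $\xi$ modulo $W$ is at most $e^{-k/5000}$.
\end{lemma}
\begin{proof}
Note that $W=e^{(1+o(1))k}$ and that a minimal word has length $t\le k$. Suppose first that $m_t>X^4$. By (F1), the other letters can be chosen in at most $3X^2$ ways. They confine $m_t$ to one class to a modulus which is at least $W/X$. So such words contribute at most $3X^2(X^{-4}+kX/W)\le4X^{-2}$.

For the other words, $e^{b-1}<A(w)\le e^b$ with an integer $b\in[k/20,k/4+1]$. It suffices to show that at most $e^{b-b/201}$ words occur for each $b$. Let $A'$ be the $k^{10}$-smooth part of $A(w)$.

\noindent{\sc Case $A'>e^{b/10}$.} By Rankin's method, the number of possible values of $A(w)$ is at most
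$$
e^{b-b/200}\prod_{\ell\le k^{10}}(1-\ell^{-19/20})^{-1}=e^{b-b/200+O(\sqrt k)}.
$$
The value $A(w)$ determines $B(w)$ modulo $W$, hence $B(w)$ itself, hence the top. By (F2), at most $k$ chains remain.

\noindent{\sc Case $A'\le e^{b/10}$.} By Dirichlet's approximation theorem, there are integers $u,v$ with $|u|\le\sqrt W$, $1\le v\le\sqrt W$ and $vq\equiv u\pmod W$. Put $y_t=u$ and $y_{j-1}=m_jy_j+v$. Then $y_j\equiv vp_j\pmod W$, so $y_j\ne0$. Also $|y_j|\le2A(w)\sqrt W<W/2$, so $y_0$ is determined by $\xi$.

The $k^{10}$-smooth parts of the letters are even, so by (F1) their sequence can be chosen in at most $3e^{b/5}$ ways. There remain at most $b/(10\log k)$ prime factors. Each has at most $k$ possible positions. Once $m_1,\dots,m_{j-1}$ are known, a prime at position $j$ divides the known nonzero integer $y_{j-1}-v$, and so has at most $k$ possible values. The total is at most $3ke^{2b/5}$.
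\end{proof}

\begin{lemma}\label{lem:source}
For each $\kappa\in(0,1)$ there are $\beta\in(0,1)$, $\gamma>0$ and $C_0$ such that the following holds for large $k$. Call a prime medium if it lies in $(\sqrt k,k^{1/\beta}]$. Call a word $w$ of length $k$ regular if it is $\sqrt k$-admissible, $\log A(w)\le k^2$, and
\begin{center}
either $\log A(w)\ge C_0k$, or the part of $A(w)$ composed of medium primes is at most $A(w)^\beta$.
\end{center}
Let $b$ be an integer and $E$ a set of at most $e^{(1-\kappa)b}$ integers. Then at most $e^{(1-\gamma)b}$ regular words satisfy $e^{b-1}<A(w)\le e^b$ and $w(1)\in E$.
\end{lemma}
\begin{proof}
We may assume that $k\log2\le b\le k^2+1$. Put $\beta=\kappa/16$. Split the medium primes into $\nu=\nu(\beta)$ classes, each contained in an interval $(y,y^{1+\beta}]$ with $\sqrt k\le y\le k^{1/\beta}$. The sum of $1/\ell$ over a class is at most $1/2$. Put $x_j=w_{(j,k]}(1)$, so that $x_{j-1}=m_jx_j+1$ and $x_0\le2e^b$.

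For a given class, let $J_j$ be the number of prime factors of $m_j$ in the class, with multiplicity. Call the position $j$
\begin{itemize}
\item {\it heavy} if $J_j>y^{\beta/2}$;
\item {\it crowded} if $1\le J_j\le y^{\beta/2}$ and $x_j$ has more than $y^{4\beta}$ distinct prime factors in the class.
\end{itemize}
In both cases the prime factors of $m_j$ in the class are called {\it awkward}.

\noindent{\sc Case 1: the product of all awkward prime factors is at most $e^{\beta b}$.}
We show that $w$ is nearly determined by $x_0\in E$. Put $P=\prod_{\ell\le\sqrt k}\ell$, and choose $x$ such that the numbers $n_j=w_{(j,k]}(x)$ are coprime to $P$. Record the following data.
\begin{itemize}
\item The $\sqrt k$-smooth part $A'$ of $A(w)$. It has at most $(2b+1)^{\sqrt k}$ values.
\item The residue of $n_0$ modulo $PA'$. It has at most $P$ values, since $n_0\equiv x_0\pmod{A(w)}$.
\item For each prime factor exceeding $\sqrt k$ of each letter, its position and its type. The type says whether the prime is medium and, if so, gives its class and says whether it is awkward.
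\end{itemize}
There are at most $2b/\log k=o(b)$ such primes, and $k\le2b$. Hence there are $e^{o(b)}$ records.

Now recover $m_1,m_2,\dots$ in turn. At stage $j$ we know $x_{j-1}$ and the residue of $n_{j-1}$ modulo $PA'/(s_1\cdots s_{j-1})$. That residue determines $s_j$, the smooth part of $n_{j-1}-1$. Each prime factor $\ell$ of $r_j$ divides $x_{j-1}-1=m_jx_j$. The number of choices for $\ell$ is therefore at most $k^3\le\ell^{3\beta}$ if $\ell$ is not medium, at most $2y^{4\beta}\le\ell^{5\beta}$ if it is medium and not awkward, and at most $y^{1+\beta}\le\ell^2$ if it is awkward. Once $m_j$ is known, so are the data for stage $j+1$. Thus each record leaves at most $e^{7\beta b}$ words, and Case 1 contributes at most $e^{(1-\kappa/2)b}$.

\noindent{\sc Case 2: that product exceeds $e^{\beta b}$.}
Regularity gives $b\ge C_0k$. We use neither admissibility nor $E$. For some class, which we fix,
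\begin{equation}\label{eq:awkward}
\sum_{j\text{ heavy or crowded}}J_j\log y\ge\frac{\beta b}{2\nu}.
\end{equation}
The {\it pattern} of $w$ consists of the numbers $a_j=\lceil\log m_j/\log2\rceil$ and $J_j$, and the set of crowded positions. Since $\sum J_j\le\sum a_j\le3b$, there are at most $\binom{3b+k}k^22^k$ patterns. This is at most $e^{\beta^2b/(100\nu)}$ if $C_0$ is large. Fix a pattern that occurs, and choose the $m_j$ independently and uniformly in $(2^{a_j-1},2^{a_j}]$. There are at most $e^b$ outcomes. We bound the probability that the outcome has the given pattern.

If $j$ is heavy, then $m_j$ must be divisible by a product $d$ of $J=J_j$ primes of the class. With $t=y^{\beta/2}<J$, this has probability at most
$$
2\sum_d\frac1d\le2t^{-J}\prod_\ell\Big(1-\frac t\ell\Big)^{-1}\le2t^{-J}e^t\le y^{-\beta J/4}.
$$

Call a crowded $j$ {\it linked} if there is a crowded $j'<j$, and the largest such $j'$ satisfies $\sum_{j'<i<j}a_i\le y^\beta$. At most $1+3by^{-\beta}$ crowded positions are not linked, and they contribute $o(b)$ to \eqref{eq:awkward}. For a linked $j$, put $u=w_{(j',j-1]}$. Then
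$$
x_{j'}=A(u)x_jm_j+u(1),
$$
and $u(1)$ has at most $y^\beta$ prime factors in the class. So $x_{j'}$ must have at least $y^{4\beta}-y^\beta$ prime factors in the class that do not divide $A(u)x_j$. Condition on $u$ and $x_j$, and put $J=J_j$. Since $2^{a_j}>y^J$, the expected number of $J$-element sets of such prime factors is at most
$$
\frac1{J!}\big(1+2^{1-a_j}y^{(1+\beta)J}\big)\le\frac{3y^{\beta J}}{J!}.
$$
The requirement forces at least $(y^{4\beta}/2)^J/J!$ such sets, so its conditional probability is at most $y^{-\beta J}$.

Expose first the letters at positions that are not crowded, and then the others in decreasing order of position. The bounds then multiply. By \eqref{eq:awkward}, the probability is at most $\exp(-\beta^2b/(8\nu)+o(b))$. Summing over patterns and classes proves the lemma with $\gamma=\beta^2/(10\nu)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:condensed}}

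The plan is as follows. If the theorem failed, long subwords of a random chain would be almost independent. We show, however, that a subword of length about $\ell\log\ell$ nearly determines the residues modulo $\ell$ of its top and bottom. These residues have large entropy, so neighbouring subwords share too much information.

Suppose, then, that the theorem is false. Along some sequence $L\to\infty$ there are $q>L$ and $a=o(L\log L)$ such that the set $\cW$ of words being counted satisfies $\log|\cW|\ge a-o(L)$. All asymptotic notation below refers to this sequence. Choose $\sigma$ with $\sigma\log L\to\infty$ and $\sigma a=o(L)$. Let $\bw=(m_1,\dots,m_L)$ be uniformly distributed on $\cW$, and let $p_0,\dots,p_L=q$ be its chain. Then
\begin{equation}\label{eq:full}
(1+\sigma)\,\me\log A(\bw)\le\Ent(\bw)+o(L).
\end{equation}
By \eqref{eq:row2}, uniformly in $k\le L$ exceeding any fixed positive power of $L$,
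\begin{equation}\label{eq:block}
\sum_{|w|\le k,\ w\ \sqrt k\text{-admissible}}A(w)^{-1-\sigma}\le e^{o(k)}.
\end{equation}
So, by \eqref{eq:gibbs}, every interval $I$ of at most $k$ positions satisfies
\begin{equation}\label{eq:blockent}
\Ent(\bw_I)\le(1+\sigma)\,\me\log A(\bw_I)+o(k).
\end{equation}

Put $\eps=10^{-6}$, $S=\lfloor\log L/\log8\rfloor$ and $z=2^S$. For $S\le j<2S$, let $\cP_j$ be the set of primes in $(2^j,2^{j+1}]$. Their union $\cP$ is the set of primes in $(z,z^2]$, and $z^2\le L^{2/3}$. Put $Y_{j,i}=(p_i\bmod\ell)_{\ell\in\cP_j}$.

\medskip
\noindent{\sc Step 1. The residues have large entropy.} We claim that
\begin{equation}\label{eq:resent}
\sum_{0<i<L}\Ent(Y_{j,i})\ge\frac{2^jL}{6000},\quad S\le j<2S.
\end{equation}
Put $k=2^j$ and $I=(i,i+k]$. The word $\bw_I$ consists of a minimal word, in the sense of Lemma \ref{lem:class}, followed by a remainder. Given $p_{i+k}$, the remainder determines the bottom of the minimal word. By Lemma \ref{lem:class} and \eqref{eq:block}, the sum of $A(w)^{-1-\sigma}$ over the values $w$ of $\bw_I$ compatible with given $p_{i+k}$ and $Y_{j,i}$ is at most $e^{-k/5000+o(k)}$. Hence, by \eqref{eq:gibbs},
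\begin{align*}
\Ent(Y_{j,i})&\ge\Ent(\bw_I\mid p_{i+k})-\Ent(\bw_I\mid p_{i+k},Y_{j,i})\\
&\ge\Ent(\bw_I\mid\bw_{(i+k,L]})-(1+\sigma)\,\me\log A(\bw_I)+\frac k{5000}-o(k).
\end{align*}
Sum over the $i\in(0,L-k]$ in one class modulo $k$, and use \eqref{eq:blockent} for the two end pieces. By the chain rule and \eqref{eq:full}, the result is at least $L/5000-o(L)$. Summing over the $k$ classes gives \eqref{eq:resent}.

\medskip
\noindent{\sc Step 2. Neighbouring blocks share little information.} Put $R=\lceil S/\eps\rceil$ and let $\tau$ be an integer. For $S\le j\le2S$, the {\it cut points of level $j$} are $0$, $L$ and the integers between them congruent to $\tau$ modulo $R2^j$. They divide $(0,L]$ into at most $L/(R2^j)+2$ {\it blocks of level $j$}. A {\it junction of level $j$} is a cut point of level $j$ but not of level $j+1$. Averaging \eqref{eq:resent} over $\tau$, we can fix $\tau$ so that
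\begin{equation}\label{eq:junction}
\sum_{S\le j<2S}\ \sum_{\text{junctions }i\text{ of level }j}\Ent(Y_{j,i})\ge\frac{SL}{12000R}\ge50\eps^2L.
\end{equation}
Let $F_j$ be the sum of $\Ent(\bw_I)$ over the blocks of level $j$. Then $F_{2S}\ge\Ent(\bw)$, so \eqref{eq:full} and \eqref{eq:blockent} give $F_S-F_{2S}=o(L)$. Moreover, $F_j-F_{j+1}$ is the sum, over the junctions of level $j$, of the mutual information between the two adjacent blocks.

For $\ell\in\cP_j$, define subsets of $\mathbb F_\ell^\times$ by $U_\ell(0)=\mathbb F_\ell^\times$ and, for $i\ge1$,
$$
U'_\ell(i)=\begin{cases}\mathbb F_\ell^\times,&\ell\mid m_i,\\ \{(x-1)/m_i:\ x\in U_\ell(i-1),\ x\ne1\},&\ell\nmid m_i,\end{cases}
$$
where $U_\ell(i)=\mathbb F_\ell^\times$ if $i$ is a cut point of level $j$, and $U_\ell(i)=U'_\ell(i)$ otherwise. Both sets contain $p_i\bmod\ell$. For a block $I=(i,i']$ of level $j$, the set $U'_\ell(i')$ is determined by $\bw_I$. Also, $Y_{j,i}$ is a function of $\bw_I$ and $Y_{j,i'}$. Hence
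$$
\Ent(Y_{j,i}\mid\bw_I)\le\Ent(Y_{j,i'}\mid\bw_I)\le\me\sum_{\ell\in\cP_j}\log|U'_\ell(i')|.
$$
Each block of level $j$ is adjacent to at most one junction of level $j$. Applying \eqref{eq:mutual} at every junction and using \eqref{eq:junction}, we obtain
\begin{equation}\label{eq:Sigma}
\Sigma:=\me\sum_{S\le j<2S}\ \sum_{\text{blocks }(i,i']\text{ of level }j}\ \sum_{\ell\in\cP_j}\log|U'_\ell(i')|\ge50\eps^2L-o(L).
\end{equation}
The remaining steps show that $\Sigma$ is smaller than this.

\medskip
\noindent{\sc Step 3. The class $1$ is seldom available.} Say that $\ell\in\cP_j$ has a {\it hit} at time $i\in[0,L)$ if $\ell\mid m_{i+1}$. In that case $1\in U_\ell(i)$. Divide the times into {\it runs} for $\ell$, starting a new run at each cut point of level $j$ and after each hit. Within a run, $|U_\ell(i)|$ does not increase, and it takes distinct values at the times when $1\in U_\ell(i)$. The total number of runs is at most
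$$
\frac a{\log z}+\sum_j\Big(\frac L{R2^j}+2\Big)|\cP_j|=o(L).
$$

Let $\Lambda$ be the sum of $\log(\ell/|U_\ell(i)|)$ over all hits. We show that
\begin{equation}\label{eq:Lambda}
\me\Lambda=o(L).
\end{equation}
Put $\omega_{i,\ell}=(\ell/|U_\ell(i)|)^{1/2}$ if $1\in U_\ell(i)$, and $\omega_{i,\ell}=0$ otherwise. This is a function of the first $i$ letters. Apply Lemma \ref{lem:row}, taking for $|u|=i$
$$
f_u(r)=\frac{r^{-1-\sigma}}{Z_i}\prod_{\ell\in\cP,\ \ell\mid r}\omega_{i,\ell},\qquad
Z_i=\Big(1+\frac C{\sigma\log z}\Big)\exp\Big(2\sum_{\ell\in\cP}\frac{\omega_{i,\ell}}\ell\Big).
$$
Lemma \ref{lem:conv} and the Euler product show that $\sum_rf_u(r)\le1$. The sum of $\omega_{i,\ell}/\ell$ over a run is at most $\sum_{v\le\ell}(\ell v)^{-1/2}\le2$. Thus $\prod_iZ_i=e^{o(L)}$ uniformly on $\cW$, and
$$
\sum_{w\in\cW}A(w)^{-1-\sigma}e^{\Lambda/2}\le e^{o(L)}.
$$
Now \eqref{eq:Lambda} follows from \eqref{eq:gibbs} and \eqref{eq:full}.

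Put $\theta_i=\sum_{\ell\in\cP}\1_{\{1\in U_\ell(i)\}}/|U_\ell(i)|$. A run ending with a hit at time $i$ contributes at most $1+\log(\ell/|U_\ell(i)|)$ to $\sum_i\theta_i$. Any other run is the last in its block and contributes at most $1+\log\ell$. Since $\sum_{\ell\in\cP_j}\log\ell\le2^{j+1}$, we have
\begin{equation}\label{eq:logsum}
\sum_j\Big(\frac L{R2^j}+2\Big)\sum_{\ell\in\cP_j}\log\ell\le2\eps L+o(L).
\end{equation}
Therefore
\begin{equation}\label{eq:hazard}
\me\sum_{0\le i<L}\theta_i\le3\eps L.
\end{equation}

\medskip
\noindent{\sc Step 4. The sets $U_\ell(i)$ are usually small.} Call $\ell$ {\it active} at time $i$ if $|U_\ell(i)|\ge\ell^\eps$, and let $\mu_i\le1$ be the sum of $1/\ell$ over the active primes. We claim that
\begin{equation}\label{eq:active}
\me\sum_{0\le i<L}\mu_i\le6\eps L.
\end{equation}
Take $\beta,\gamma,C_0$ from Lemma \ref{lem:source} with $\kappa=\eps/40$.

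We first choose a length $k$ for which most subwords are regular. Put $T=\lceil4C_0/(\beta\eps)\rceil$ and $k_t=\lceil z^{\eps(\beta/3)^t/10}\rceil$ for $1\le t\le T$. These lengths have disjoint ranges of medium primes. At most $a/k_t=o(L)$ subwords of length $k_t$ have $\log A>k_t^2$. Any other irregular subword of length $k_t$ has $\log A<C_0k_t$, and its medium part exceeds $2^{\beta k_t}$. Let $\mathcal U$ be the union of all intervals $I$ with $\log A(\bw_I)<C_0|I|$. Some subfamily of these intervals covers $\mathcal U$ with multiplicity at most two, so $\sum_{i\in\mathcal U}\log m_i\le2C_0L$. Each position lies in at most $k_t$ subwords of length $k_t$. So the number of irregular subwords of the second kind, summed over $t$, is at most $2C_0L/(\beta\log2)\le\eps TL$. Hence, for some $k=k_t\le z^{\eps/10}$, the expected number of irregular subwords $\bw_{(i,i+k]}$ is at most $\eps L+o(L)$. Fix this $k$.

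Put
$$
G_i(x)=\sum_{\ell\text{ active at time }i}\Big(\frac{\1_{\{x\bmod\ell\,\in\,U_\ell(i)\}}}{|U_\ell(i)|}-\frac1\ell\Big).
$$
This function is determined by $\bw_{(0,i]}$. Call $i$ {\it exceptional} if $w=\bw_{(i,i+k]}$ is regular and $G_i(w(1))<-\eps$. Given $\bw_{(0,i]}$, Lemmas \ref{lem:moment} and \ref{lem:source} show that the sum of $1/A(w)$ over such words is at most $\sum_{b\ge k\log2}e^{1-\gamma b}\le e^{-\gamma k/2}$. Apply \eqref{eq:gibbs} to $A(w)^{-1-\sigma}$, multiplied by $e^{\gamma k/2}$ on these words. By \eqref{eq:block},
$$
\Ent(\bw_{(i,i+k]}\mid\bw_{(0,i]})+\frac{\gamma k}2\,\mathbb P\{i\text{ is exceptional}\}\le(1+\sigma)\,\me\log A(\bw_{(i,i+k]})+o(k).
$$
Sum over each class of $i$ modulo $k$ as in Step 1. It follows from \eqref{eq:full} that the expected number of exceptional $i$ is $o(L)$.

Only $o(L)$ times $i$ have a cut point in $(i,i+k]$. Consider any other $i$ which is not exceptional and for which $\bw_{(i,i+k]}$ is regular. Put $x_t=\bw_{(t,i+k]}(1)$, so that $x_{t-1}=m_tx_t+1$ and $x_{i+k}=1$. Suppose that $x_i\bmod\ell\in U_\ell(i)$ and that $\ell\nmid m_tx_t$ for $i<t\le i+k$. By induction, $x_t\bmod\ell\in U_\ell(t)$ for these $t$. Thus $1\in U_\ell(i+k)$, and also $|U_\ell(i+k)|\le|U_\ell(i)|$. At most $k^4\le z^{\eps/2}$ primes divide some $m_tx_t$, and each contributes at most $z^{-\eps}$ to $G_i(x_i)+\mu_i$. Consequently,
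$$
\theta_{i+k}\ge G_i(x_i)+\mu_i-o(1)\ge\mu_i-\eps-o(1).
$$
The expected number of times not covered by this argument is at most $\eps L+o(L)$. Together with \eqref{eq:hazard}, this proves \eqref{eq:active}.

\medskip
\noindent{\sc Step 5. Conclusion.} Let $(i,i']$ be a block of level $j$ and let $\ell\in\cP_j$. Suppose that $\ell$ is inactive at some time $t\in[i,i')$. If there is no hit in $[t,i')$, then $|U'_\ell(i')|<\ell^\eps$. Otherwise the first such hit contributes at least $(1-\eps)\log\ell$ to $\Lambda$. In both cases $\log|U'_\ell(i')|$ is at most $\eps\log\ell$ plus the contribution of this block and this prime to $\Lambda$.

If instead $\ell$ is active throughout $[i,i')$ and the block has full length $R2^j$, then
$$
\log|U'_\ell(i')|\le\sum_{i\le t<i'}\frac{\log\ell}{R2^j}\le3\eps\sum_{i\le t<i'}\frac1\ell.
$$
The incomplete blocks contribute $O(z^2)$ to $\Sigma$. By \eqref{eq:logsum}, \eqref{eq:Lambda} and \eqref{eq:active},
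$$
\Sigma\le2\eps^2L+\me\Lambda+3\eps\,\me\sum_t\mu_t+o(L)\le20\eps^2L+o(L).
$$
This contradicts \eqref{eq:Sigma}, and Theorem \ref{thm:condensed} is proved.\qed

\subsection{Proof of Theorem \ref{thm:height}}

We consider only primes up to $x$. Note that $\log x\le e^n$ and $\sum_{q\le x}1/q\le2n$.

Take $C_1$ from Lemma \ref{lem:BT} and define $\eta$ by $C_1\eta^{1/6}=1/2$. Take $D=D(\eta)$ from Lemma \ref{lem:almostall}, and put
$$
C_2=1+6D\log(1/\eta),\qquad K=C_2+9.
$$
Let $v_0$ be a constant that is large in terms of $K$. Finally, put
$$
y=\exp(v_0n\log n),\qquad L=\lceil(2v_0+K+1)n/c_*\rceil.
$$
Call a multiplier {\it tiny} if it is at most $n^{30}$.

\medskip
\noindent{\sc Step 1. Three sparse sets.} Let $\cB_1$ be the set of primes $p\le y$ with $H(p)\ge2L$. Each of them is the top of a chain of length $L$ whose bottom $q$ has $H(q)\ge L$, so that $q>L$. Its word has $\log A\le v_0n\log n\le c_*L\log L-1$. Split the words according to the integer $\lceil\log A\rceil$ and apply Theorem \ref{thm:condensed}. This gives
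$$
\sum_{p\in\cB_1}\frac1p\le2nL^2e^{1-c_*L}\le e^{-Kn}.
$$

Let $\cB_2$ be the set of primes $q>y$ for which \eqref{eq:good} fails for some power of two $M\ge n^{30}$ with $\log M\le(\log q)/(4D)$. By Lemma \ref{lem:almostall}, applied on dyadic intervals,
$$
\sum_{q\in\cB_2}\frac1q\le3e^{-Kn}(2\log x)^2\le e^{(3-K)n}.
$$

Put $v_{j+1}=v_j^{1.1}$. The {\it $j$th window} is the interval $(e^{v_jn\log n},e^{v_{j+1}n\log n}]$. At most $n$ windows meet $[1,x]$, and for these $\log v_j\le n$. Put $L_j=\lceil3Kn/\log v_j\rceil\le6Kn/\log v_j$. Let $\cB_3$ be the set of tops of chains which, for some $j$, lie in the $j$th window, have length $L_j$, and have at least $L_j/2$ tiny multipliers.

Fix $j$ and write $v=v_j$, $k=L_j$ and $t=v^{1.1}n\log n$. The words in question are $n$-admissible and satisfy $A(w)\le e^t$. Choose $\lceil k/2\rceil$ tiny positions and sum over the smooth parts by \eqref{eq:row1}. Then apply Lemma \ref{lem:conv} with $\sigma=k/t$ to the rough parts. We obtain
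\begin{align*}
\sum_w\frac1{A(w)}&\le e^{2n}2^k\,V_n(30\log n)^{\lceil k/2\rceil}\,V_n^{\ast(\lfloor k/2\rfloor)}(t)\\
&\le e^{2n}C^k\Big(1+\frac{Ct}{k\log n}\Big)^{k/2}\le e^{2n}\big(Cv^{1.1}\log v\big)^{k/2}.
\end{align*}
For each word, Lemma \ref{lem:large} with $Z=(nv)^{10}$ shows that the sum of $1/q$ over the possible bottoms is at most $2e^n(CK/v)^k$. Since the top exceeds $A(w)q$ and $v_0$ is large, the window contributes at most $2e^{3n}v^{-k/3}\le2e^{(3-K)n}$ to the sum of reciprocals of $\cB_3$.

Altogether, $\cB=\cB_1\cup\cB_2\cup\cB_3$ satisfies
\begin{equation}\label{eq:bad}
\sum_{p\in\cB}\frac1p\le e^{(5-K)n}.
\end{equation}

\medskip
\noindent{\sc Step 2. Chains avoiding these sets.} Call a chain {\it clean} if all its primes exceed $y$ and lie outside $\cB$. Consider a clean chain of length $k$.

The steps whose upper prime lies in the $j$th window split into groups of $L_j$ consecutive steps inside the window, and at most $L_j$ other steps. Fewer than half of the multipliers in each group are tiny, because the chain avoids $\cB_3$. Also $\sum_jL_j\le66Kn/\log v_0\le n$. So the chain has at most $k/2+n$ tiny multipliers.

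A step with $\log(2m_i)>(\log p_i)/(4D)$ has $\log p_{i-1}\ge(1+1/(8D))\log p_i$. There are at most $16Dn$ such steps. Every remaining step is $\eta$-good in the sense of Lemma \ref{lem:BT}, because the chain avoids $\cB_2$. Thus at least $k/2-17Dn$ steps are $\eta$-good. By that lemma, for every $q$,
\begin{equation}\label{eq:clean}
\sum_{\text{clean chains of length }k\text{ with bottom }q}\frac1{A(w)}\le C_1^k\eta^{(k/2-17Dn)/3}\log x\le2^{-k}e^{C_2n}.
\end{equation}

\medskip
\noindent{\sc Step 3. Conclusion.} Put $k_0=\lceil2Kn\rceil$ and choose $C_*$ so that $C_*n\ge2L+k_0$. Let $H(p)\ge C_*n$, and follow a longest chain from $p_0=p$. For $i\le k_0$ we have $H(p_i)\ge2L$, so $p_i$ exceeds $y$ or lies in $\cB_1$. Hence one of the following holds:
\begin{itemize}
\item $p\in\cB$;
\item $p$ is the top of a clean chain of length $k_0$;
\item $p$ is the top of a clean chain with bottom $mq+1$, where $q\in\cB$ and $m\le x$.
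\end{itemize}
By \eqref{eq:bad} and \eqref{eq:clean}, the sum of $1/p$ over these primes is at most
$$
e^{(5-K)n}+2n\,2^{-k_0}e^{C_2n}+e^{(5-K)n}\cdot2e^n\cdot2e^{C_2n}\le e^{-n}.
$$
This proves Theorem \ref{thm:height}.\qed

\subsection{Proof of Theorem \ref{thm:iterates}}

Put $n=\log\log x$. Discard the integers $N\le x$ having a prime factor $p$ with $H(p)\ge C_*n$. By Theorem \ref{thm:height}, there are at most $x/\log x$ of them. Say that $d\ge2$ {\it occurs below} $N$ if $d\mid N$, or if $d\mid p'-1$ for some $p'$ in the Pratt tree of a prime factor of $N$. By Lemma \ref{lem:BT} with $j=0$, the number of remaining $N\le x$ below which $d$ occurs is at most
\begin{equation}\label{eq:occurs}
\frac xd+\sum_{p'\le x,\ p'\equiv1\ ({\rm mod}\ d)}\frac x{p'}\sum_{0\le k<C_*n}C_1^k\log x\le\frac{x(\log x)^{C_3}}d
\end{equation}
for an absolute constant $C_3$. Every prime dividing some $\varphi_j(N)$ occurs below $N$. This proves (b) with $C^*=C_3+1$.

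The lower bound in (a) is Proposition \ref{known}(b). For the upper bound we use a reduction similar to Harland's \cite{Harland}. Since $\lambda$ commutes with least common multiples, $\mathcal L(N)$ is the maximum of $\mathcal L(p^f)$ over the prime powers $p^f\mid N$. Since $\lambda(p^f)\mid p^{f-1}(p-1)$, we have $\mathcal L(p^f)\le f+\mathcal L(p-1)$. Hence $\mathcal L(N)\le f_0+\dots+f_k$ for some prime powers with $p_0^{f_0}\mid N$ and $p_i^{f_i}\mid p_{i-1}-1$. Here $k+1\le H(p_0)<C_*n$.

Put $Z=(\log x)^{2C_3+2}$. The sum of $1/d$ over the proper prime powers $d>Z$ is $O(Z^{-1/2})$. So, by \eqref{eq:occurs}, for all but $O(x/\log x)$ integers $N\le x$ no such $d$ occurs below $N$. Let $i_0$ be the first index with $f_{i_0}\ge2$, if there is one. For $i>i_0$ we have $p_i^{f_i-1}\le p_{i-1}/p_i$, and therefore $\prod_ip_i^{f_i-1}\le p_{i_0}^{f_{i_0}}\le Z$. It follows that $\mathcal L(N)\le C_*n+\log Z/\log2\ll\log\log x$.\qed

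\section{Appendix}

We use three standard sieve results.
\begin{enumerate}
\item[(S1)] Let $a,a',b,b'$ be positive integers with $E=aa'|ab'-a'b|\ne0$. The number of $m\le M$ with $am+b$ prime is $O\big((a/\varphi(a))M/\log2M\big)$. The number with both $am+b$ and $a'm+b'$ prime is $O\big((E/\varphi(E))^2M/(\log2M)^2\big)$. See \cite[Chapter 2]{HR}.
\item[(S2)] For $R\ge2$ there are real numbers $\lambda_d$, $d\le R$, with $\lambda_1=1$, $|\lambda_d|\le1$ and $\sum_{d,d'}\lambda_d\lambda_{d'}/[d,d']\le1/\log R$. These are Selberg's weights; see \cite[Chapter 3]{HR}.
\item[(S3)] Suppose that a set of integers in $(Q,2Q]$ avoids $k<\ell$ classes modulo each prime $\ell$ of a set $\mathcal Q$. Then it has at most $2Q/G$ elements. Here $G=\sum_d\prod_{\ell\mid d}k/(\ell-k)$, summed over the squarefree $d\le\sqrt Q$ composed of primes of $\mathcal Q$. See \cite[Theorem 7.14]{IK}.
\end{enumerate}

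For a chain, put $a_i=\lceil\log m_i/\log2\rceil$. Given $\eta\in(0,1]$, call the $i$th step {\it $\eta$-good} if
\begin{equation}\label{eq:good}
\#\{m\le M: mq+1\text{ is prime}\}\le\frac{\eta M}{\log M}
\end{equation}
holds with $q=p_i$ and $M=2^{a_i}$.

\begin{lemma}\label{lem:BT}
There is an absolute constant $C_1\ge1$ with the following property. For $x\ge3$ and real $j$, the sum of $1/A(w)$ over the chains of length $k$ with a given bottom, top at most $x$, and at least $j$ steps that are $\eta$-good, is at most $C_1^k\eta^{j/3}\log x$.
\end{lemma}
\begin{proof}
We may assume that $k\ge1$. Fix $a_1,\dots,a_k$ and the set of good steps, and build the chain from the bottom. By (S1), there are $O(2^{a_i}/a_i)$ choices for $m_i$. At a good step there are $O(\eta2^{a_i}/a_i)$.

We may also choose $m_{i+1}$ and $m_i$ together. With $q=p_{i+1}$ and $m_i$ fixed, the forms $qm+1$ and $m_iqm+m_i+1$ have $E=m_iq^3$. Since $(m/\varphi(m))^2$ is bounded on average, (S1) leaves $O(2^{a_i+a_{i+1}}/a_{i+1}^2)$ pairs.

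Thus the sum of $1/A(w)$ is at most $C^k\prod_ia_i^{-1}$ times any one of
$$
\eta^j,\qquad\prod_{i<k,\ i\text{ odd}}\min(1,a_i/a_{i+1}),\qquad\prod_{i<k,\ i\text{ even}}\min(1,a_i/a_{i+1}).
$$
The geometric mean of these three numbers is
$$
\eta^{j/3}\Big(\frac{a_1}{a_k}\Big)^{1/6}\prod_{i<k}\min\Big(\frac{a_i}{a_{i+1}},\frac{a_{i+1}}{a_i}\Big)^{1/6}.
$$
Drop the factor $a_k^{-1/6}$ and sum over $a_k,\dots,a_2$ in turn. Each summation contributes $O(1)$. The sum over $a_1\le2\log x$ contributes $O(\log x)$, and there are at most $2^k$ sets of good steps.
\end{proof}

The next lemma improves the Brun--Titchmarsh inequality for almost all moduli, in the spirit of Hooley \cite{Hooley}. The point is the very small exceptional set. Concentration for randomly sifted intervals also underlies \cite{BFT}.

\begin{lemma}\label{lem:almostall}
For each $\eta\in(0,1]$ there is $D\ge1$ such that the following holds for $K\ge1$ and $n\ge n_0(\eta,K)$. If $M\ge n^{30}$ and $Q$ are integers with $\log Q\ge D(Kn+\log M)$, then \eqref{eq:good} fails for at most $3Qe^{-Kn}$ primes $q\in(Q,2Q]$.
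\end{lemma}
\begin{proof}
Let $u$ be large in terms of $\eta$, and put $D=5(2u+3)$. Let $\ell$ run over the primes in $(M^3,M^u]$, and put
$$
\rho_\ell=\frac1{\ell-M+1},\qquad\mu=\sum_\ell\rho_\ell=\log u+O(1),\qquad\mu'=\sum_\ell\rho_\ell(1-\rho_\ell).
$$
For an integer $q$ and $m\le M$, let $\omega_m$ be the number of these primes that divide $mq+1$. With the weights of (S2) for $R=M^{1/20}$, put
$$
\nu_m=\Big(\sum_{d\mid mq+1}\lambda_d\Big)^2\le M^{1/10},\qquad\Phi(q)=\sum_{m\le M}\nu_m\big((\omega_m-\mu)^2-\mu'\big).
$$
If $q>Q$ is prime, then $\sum_m\nu_m\le21M/\log M$. If $mq+1$ is prime too, then $\nu_m=1$ and $\omega_m=0$. So, when $|\Phi(q)|\le M/\log M$, the left side of \eqref{eq:good} is at most $(1+21\mu)\mu^{-2}M/\log M$. For large $u$, this gives \eqref{eq:good}.

Let $r$ be the least even integer with $r\ge5Kn/\log M$. Then $r\le n$ and $Q\ge M^{(2u+3)r}$. The function $\Phi$ is a linear combination of indicators of residue classes, with coefficients of total absolute value at most $M^{2u+2}$. Hence the average of $\Phi^r$ over $(Q,2Q]$ is at most $\me\Phi^r+M^{-r}$, where $\me$ denotes the average over a full period.

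Over a full period, the events $\{\ell\mid mq+1\}$ are independent of the $\nu_m$. Their joint law is that of independent events of probabilities $\rho_\ell$, conditioned on at most one of them occurring for each $\ell$. Indeed, in both laws the ratio of the probability of a given single $m$ to that of none is $1/(\ell-M)$. The conditioning event has probability at least $1/2$. So, at the cost of a factor $2$, we may assume that the events are independent.

Given the $\nu_m$, $\Phi$ is then a sum of $M$ independent centred variables. Since $\me e^{\omega_m}\le e^{2\mu}$, each has $r$th moment at most $(C_ur^2M^{1/10})^r$, where $C_u$ depends only on $u$. At most $r^rM^{r/2}$ terms in the expansion of $\Phi^r$ have nonzero mean. As $r^3\le M^{1/10}$, we get $\me\Phi^r\le2(C_uM^{7/10})^r$. By Markov's inequality, $|\Phi(q)|>M/\log M$ for at most $3QM^{-r/5}\le3Qe^{-Kn}$ integers $q\in(Q,2Q]$.
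\end{proof}

The following is a simplified form of the uniform sieve bound of \cite[Section 5]{FKL}.

\begin{lemma}\label{lem:large}
Let $Z$ and $Q$ be large, with $Q$ an integer. Let $w$ be a word of length $k\ge1$ with $\max(k,\log A(w))\le Z^{1/5}$. Then at most $Q(Ck\log Z/\log Q)^k$ primes $q\in(Q,2Q]$ are bottoms of chains with word $w$.
\end{lemma}
\begin{proof}
We may assume that $Z<Q^{1/(10k)}$. Let $\mathcal Q$ consist of the primes in $(Z,Q^{1/(10k)}]$ that do not divide $\Delta=A(w)\prod_{i<j}B(w_{(i,j]})$. Since $\log\Delta\le2Z^{3/5}$,
$$
\sum_{\ell\in\mathcal Q}\frac1\ell\ge\log\frac{\log Q}{k\log Z}-C.
$$
For $\ell\in\mathcal Q$, the forms $w_{(i,k]}(q)$, $1\le i\le k$, have $k$ distinct roots modulo $\ell$, so (S3) applies. Form a random $d$ by including each $\ell\in\mathcal Q$ independently with probability $k/\ell$. Then
$$G=\mathbb P\{d\le\sqrt Q\}\prod_{\ell\in\mathcal Q}(1-k/\ell)^{-1}.$$
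As $\me\log d\le(\log Q)/10$, the probability is at least $4/5$. Hence $G\ge\frac45\exp(k\sum_{\ell\in\mathcal Q}1/\ell)$, which proves the lemma.
\end{proof}

\begin{lemma}\label{lem:moment}
Fix $\eps\in(0,1)$ and let $z$ be large. For some primes $\ell\in(z,z^2]$, let $U_\ell\subset\mathbb F_\ell$ be sets with $|U_\ell|\ge z^\eps$. Put
$$
G=\sum_\ell g_\ell,\qquad g_\ell(x)=\frac{\1_{\{x\bmod\ell\,\in\,U_\ell\}}}{|U_\ell|}-\frac1\ell .
$$
If $(\log z)^2\le b\le z^{\eps/4}$, then at most $e^{(1-\eps/40)b}$ positive integers $x\le2e^b$ satisfy $G(x)<-\eps$.
\end{lemma}
\begin{proof}
Over a full period, the $g_\ell$ are independent, centred and bounded by $z^{-\eps}$. Also $\sum_\ell\me g_\ell^2\le z^{-\eps}$. Hence $\sum_\ell\me|g_\ell|^t\le z^{-\eps t/2}$ for $t\ge2$. Put $r=\lfloor b/(16\log z)\rfloor$. Expand $G^{2r}$ and group the terms according to which indices coincide. This gives
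$$
\me G^{2r}\le(2r)^{2r}z^{-\eps r}\le z^{-\eps r/2}=e^{-\eps b/32+o(b)}.
$$
The expansion has at most $z^{4r}$ terms, each bounded by $1$ and of period at most $z^{4r}$. Therefore
$$\sum_{x\le2e^b}G(x)^{2r}\le2e^b\,\me G^{2r}+2z^{8r},$$
and $z^{8r}\le e^{b/2}$. Since $\eps^{-2r}=e^{o(b)}$, the lemma follows.
\end{proof}

\end{document}
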